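\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness and stability of proper curve shortening flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper curve shortening flow is determined by its initial curve. The result holds in every codimension, needs no bounds on the length or curvature of the curve at infinity, and allows the flow to pass through singularities. In particular, it confirms Peachey's uniqueness conjecture for all embedded initial curves of measure zero. The main ingredients are an inequality of Anderson-Chow type for the linearized flow on ramps, and a cutting construction whose error does not depend on the behavior of the flow at the cut.
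\end{abstract}

\maketitle

\section{Introduction}

A closed curve has only one smooth evolution by curve shortening flow, but for noncompact curves the solution might be influenced from infinity. Chou-Zhu \cite{CZ} constructed a flow from any complete embedded plane curve that bounds two regions of infinite area, and proved uniqueness when the ends are graphical. Uniqueness is also known for entire graphs in the plane \cite{BBBL,CK,DS}, and under bounds or growth conditions on the curvature of the solution \cite{CY,LM}. On the other hand, Peachey \cite{Pea} found a complete metric on $\R^2$ in which a properly embedded geodesic has a nonstatic evolution. He conjectured that flows which are proper as maps on space-time are unique in the flat plane. More generally, he conjectured this for all rotationally symmetric planes of nonpositive curvature that do not \emph{bloom at infinity}, meaning that circles cannot come in from infinity in finite time.\\

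The purpose of this note is to prove uniqueness in a setting that includes these planes, as well as immersed curves, higher codimension and singularities. Throughout, $N$ is a complete Riemannian manifold with a constant $K\geq 0$ and a smooth proper function $\phi:N\to[0,\infty)$ such that
\begin{equation}\label{ambient}
\sec\leq K,\qquad \nabla^2\phi(v,v)\leq |v|^2\quad\text{for all } v\in TN.
\end{equation}
This holds for $\R^d$ with $\phi=|x|^2/2$, and for every complete manifold of bounded curvature \cite{Tam}. For a plane $dr^2+\psi(r)^2d\theta^2$ of nonpositive curvature, the lifespan of the circle of radius $r$ is $\phi=\int_0^r\psi/\psi'$. Its Hessian has eigenvalues $1$ and $1-\psi\psi''/\psi'^2\leq 1$, and it is proper precisely if there is no blooming at infinity. So \eqref{ambient} holds in the setting of Peachey's conjecture.

Let $I$ be a compact interval or $\R$. We call a continuous map $\gamma:I\times[0,T]\to N$ a \emph{singular curve shortening flow} if for every compact interval $J\subset I$ the curves $\gamma(t)=\gamma(\cdot,t)$ have uniformly bounded length on $J$, and outside finitely many exceptional times $\gamma|_J$ is a smooth family of immersions whose normal velocity is the curvature vector. A time $t>0$ is \emph{regular} if it is not exceptional for any $J$. All but countably many times are regular, and nothing is assumed about the type of the singularities. The flow is \emph{proper} if $I=\R$ and $\gamma$ is a proper map.

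\begin{theorem}[uniqueness of proper flows]\label{thm_uniq}
Let $\gamma,\tilde\gamma:\R\times[0,T]\to N$ be proper singular curve shortening flows with $\gamma(0)=\tilde\gamma(0)$. Then $\gamma(t)$ and $\tilde\gamma(t)$ have the same image for all $t$, and they differ by an orientation preserving reparametrization at all times that are regular for both flows.
\end{theorem}

To our knowledge this is new even for smooth embedded flows in $\R^2$. In the planar embedded case the length bound at the initial time can be dropped as well:

\begin{theorem}[uniqueness in the plane]\label{thm_plane}
Suppose that $N$ is diffeomorphic to $\R^2$. Let $\gamma,\tilde\gamma:\R\times[0,T]\to N$ be proper continuous maps that are smooth embedded curve shortening flows for $t>0$. If $\gamma(0)=\tilde\gamma(0)$ is injective and its image has measure zero, then $\gamma(t)$ and $\tilde\gamma(t)$ agree up to reparametrization for all $t$.
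\end{theorem}

This confirms Peachey's conjecture for all embedded initial curves of measure zero, in particular for all smooth ones. We make no claim about curves of positive area. For closed curves of positive area, Lauer \cite{Lau} showed that the level set flow fattens.\\

Concerning existence, recall that Altschuler-Grayson \cite{AG} continued closed plane curves through singularities by lifting them to \emph{ramps}; see also \cite{Ang}, and \cite{Dec,Hat} for weak solutions for closed curves in higher codimension. For us, a ramp is a solution $f=f(z,t)\in N$ of
\begin{equation}\label{ramp}
f_t=a\,\nabla_zf_z,\qquad a=\frac{1}{\eps^2+|f_z|^2},
\end{equation}
where $\eps>0$. The graph $(f,\eps z)$ then moves by curve shortening flow in $N\times\R$. Given a proper locally rectifiable curve $\gamma_0:\R\to N$, choose smooth arcs $\alpha_i:[-i,i]\to N$ that are constant near their endpoints, have locally uniformly bounded length, and satisfy $\sup_{[-i,i]}d(\alpha_i,\gamma_0)\to0$. Choose $\eps_i>0$ with $i\eps_i\to0$, and let $f_i$ be the solution of \eqref{ramp} with $\eps=\eps_i$, initial condition $\alpha_i$ and fixed endpoints. It exists for all time by Lemma \ref{lem_exist}.

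\begin{cor}[canonical evolution]\label{cor_can}
For every $t\geq0$ the curves $f_i(t)$ converge as currents to a limit that depends only on $\gamma_0$ and $t$. Every proper singular curve shortening flow with initial condition $\gamma_0$ represents this limit.
\end{cor}

These results are derived from a local stability estimate. To state it, let $\alpha,\beta:[0,1]\to N$ be rectifiable arcs. Consider all sequences of Lipschitz homotopies $h_i:[0,1]^2\to N$ such that $\phi>R$ on $h_i(\{0,1\}\times[0,1])$, and such that $h_i(\cdot,0)\to\alpha$ and $h_i(\cdot,1)\to\beta$ uniformly with bounded lengths. We define $\cA_R(\alpha,\beta)$ as the infimum of $\liminf_i\mathrm{Area}(h_i)$ over these sequences, where area is counted with multiplicity. Arcs defined on other compact intervals are reparametrized affinely.

\begin{theorem}[local stability]\label{thm_stab}
Let $\gamma,\tilde\gamma:[0,1]\times[0,T]\to N$ be singular curve shortening flows whose endpoints lie in $\{\phi>R\}$ at all times. If $r+T<R$ and $\omega$ is a smooth $1$-form supported in $\{\phi\leq r\}$ with $|d\omega|\leq1$, then
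\begin{equation}\label{stab}
\bigg|\int_{\gamma(T)}\omega-\int_{\tilde\gamma(T)}\omega\,\bigg|\leq e^{KT}\left(\cA_R\big(\gamma(0),\tilde\gamma(0)\big)+4\pi T\,\frac{r+T}{R}\right).
\end{equation}
\end{theorem}

The point is that the error term does not depend on the length or curvature of the two flows, nor on how their endpoints move.\\

For closed hypersurfaces, uniqueness through cylindrical singularities is deduced from the avoidance principle, see \cite{BL} and the references therein. That principle is not available for space curves, and our argument instead resembles the approach of Bamler-Kleiner \cite{BK} to singular Ricci flows. As Haslhofer \cite{Has} observed, its analytic core is a scalar inequality for the quotient of a solution $h$ of the linearized flow by the scalar curvature, which holds in dimension three by Anderson-Chow \cite{AC} and under vanishing Weyl tensor by Chen-Wu \cite{CW}. This inequality leads to a semi-local estimate, which damps the errors caused by cutting the flow. For curves, the counterpart of the vanishing Weyl tensor is the identity $|A|=|H|$. If $V$ is a normal solution of the linearized flow on the graph of a ramp, and $u>0$ is the vertical component of the unit tangent, then
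\begin{equation}\label{AC}
\partial_t\frac{|V|^2}{u^2}\leq\Delta\frac{|V|^2}{u^2}+\frac2u\nabla u\cdot\nabla\frac{|V|^2}{u^2}+2K\frac{|V|^2}{u^2}.
\end{equation}
In the coordinate $z$ this inequality has divergence form, and integrating it once gives our semi-local estimate. We then cut off the ends of the given flows and replace them by ramps. This creates corners, but a corner produces area at a rate less than $\pi$, however fast it moves.

The use of ramps, and the fact that the area swept out by a family of closed ramps is controlled in time, go back to Altschuler-Grayson \cite{AG} and Perelman \cite{Per}. A bound for the flux of area from infinity is also the starting point of Daskalopoulos-Saez \cite{DS} for plane graphs. To compare approximate and exact solutions we use a nonlinear Duhamel formula, in the manner of Bressan's error formula for conservation laws \cite{Bre}.\\

Finally, it seems plausible that the evolution from Corollary \ref{cor_can} has locally only finitely many singular times in every codimension. We do not prove this here.

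\section{The proofs}

We embed $N$ isometrically in a Euclidean space. Convex combinations and mollifications of maps into $N$ are always followed by the normal projection onto $N$. In particular, two uniformly close Lipschitz arcs $\alpha,\beta$ in a fixed compact set are joined by a \emph{linear homotopy} $h$ with
\begin{equation}\label{linear}
\mathrm{Area}(h)\leq C\,\|\alpha-\beta\|_\infty\big(\mathrm{Length}(\alpha)+\mathrm{Length}(\beta)\big).
\end{equation}
Recall also that $\int_\alpha\omega$ is continuous under uniform convergence of arcs with bounded lengths.

Given $\eps>0$ and any smooth map $f=f(z,t)$ into $N$, we write $P=(f_z,\eps)\in TN\oplus\R$, so that $a=|P|^{-2}$. For a vector field $w$ along $f$, which we identify with $(w,0)$, we set $\|w\|=\int|P\wedge w|\,dz$. We measure the failure of \eqref{ramp} by
\begin{equation*}
E(f)=f_t-a\nabla_zf_z,\qquad D(f)=\int\|E(f)\|\,dt .
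\end{equation*}
If $f$ solves \eqref{ramp}, then
\begin{equation}\label{basic}
\nabla_tP=\nabla_z(a\nabla_zP),\qquad (\partial_t-a\partial_z^2)\big(\phi(f)+t\big)=1-a\nabla^2\phi(f_z,f_z)\geq0 .
\end{equation}

\begin{lemma}[existence of ramps]\label{lem_exist}
Given smooth initial and Dirichlet data that are compatible to all orders, \eqref{ramp} has a unique smooth solution on $[0,\ell]\times[t_0,T]$. It depends smoothly on the data.
\end{lemma}

\begin{proof}
Short time existence, uniqueness and smooth dependence are standard for quasilinear systems with scalar principal part \cite{LSU}. To continue the solution up to time $T$, we first bound $v=|P|$. By \eqref{basic} and Kato's inequality,
\begin{equation}\label{eq_v}
v_t\leq(av_z)_z .
\end{equation}
Let $c>0$ be a bound for the speed of the boundary data. At both endpoints we have $|av_z|\leq a|\nabla_zf_z|=|f_t|\leq c$. Hence $\sigma(z,t)=\int_0^zv$ satisfies
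\begin{equation*}
\sigma(\ell,t)\leq L:=\ell\max v(\cdot,t_0)+2c(T-t_0),\qquad \sigma_t\leq\frac{\sigma_{zz}}{\sigma_z^2}+c .
\end{equation*}
Let $\bar\sigma(z)=\frac1{2c}\log(1+\Lambda z)$, where $\Lambda$ is chosen such that $\bar\sigma(\ell)=L$. Since $\bar\sigma$ is concave, $\sigma\leq\bar\sigma$ on the parabolic boundary. Since $\bar\sigma_{zz}/\bar\sigma_z^2=-2c$, the difference $\sigma-\bar\sigma$ cannot attain a positive maximum elsewhere. Thus $\sigma\leq\bar\sigma$, and so $v(0,t)\leq\Lambda/2c$. The same bound holds at $z=\ell$, and then \eqref{eq_v} bounds $v$ everywhere.

As $N$ is complete, $f$ therefore stays in a compact set. In the ambient Euclidean space each component $p$ of $f_z$ solves an equation $p_t=(ap_z+B)_z$, where $a$ lies between positive constants, $B$ is bounded, and $ap_z+B$ is bounded at the endpoints. The De Giorgi-Nash estimate \cite{LSU} shows that $f_z$ is H\"older continuous up to the boundary, and Schauder estimates bound all higher derivatives.
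\end{proof}

The linearization of \eqref{ramp} is
\begin{equation}\label{lin}
\nabla_tw=a\nabla_z^2w-2a^2\langle f_z,\nabla_zw\rangle\nabla_zf_z+a\,\mathrm{Rm}(w,f_z)f_z .
\end{equation}

\begin{lemma}[semi-local estimate]\label{lem_semi}
Let $f$ solve \eqref{ramp} on $J\times[t_0,t_1]$ with fixed endpoints, where $J$ is a compact interval and $0\leq t_0\leq t_1\leq T$. Let $w$ be a smooth solution of \eqref{lin} that vanishes at the endpoints. Then
\begin{equation}\label{semi1}
\|w(t_1)\|\leq e^{KT}\|w(t_0)\| .
\end{equation}
If in addition $w(t_0)$ is supported in an interval that contains an endpoint of $J$ and on which $\phi(f(t_0))+t_0\geq R$, then for all $r\geq0$ we have
\begin{equation}\label{semi2}
\int_{\{\phi(f(t_1))\leq r\}}|P\wedge w|(z,t_1)\,dz\leq e^{KT}\,\frac{r+T}{R}\,\|w(t_0)\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega=P\wedge w$, and denote $\nabla_z$ by a prime. Decompose $P'=b_1P+X$ and $w'=b_2P+Y$ with $X,Y\perp P$. Then $a'=-2ab_1$, and the middle term in \eqref{lin} equals $-2ab_2P'$. Using \eqref{basic} and \eqref{lin}, we compute
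\begin{align*}
\nabla_t\Omega-(a\Omega')'&=-2ab_2P\wedge P'-a'P\wedge w'-2aP'\wedge w'+aP\wedge\mathrm{Rm}(w,f_z)f_z\\
&=-2aX\wedge Y+aP\wedge\mathrm{Rm}(w,f_z)f_z .
\end{align*}
The term $X\wedge Y$ is orthogonal to $\Omega$, because $X,Y\perp P$. The inner product of the last term with $\Omega$ is
\begin{equation*}
\langle\mathrm{Rm}(w,f_z)f_z,w\rangle\leq K|f_z\wedge w|^2\leq K|\Omega|^2 .
\end{equation*}
It follows that
\begin{equation}\label{AC2}
\partial_t|\Omega|^2\leq\partial_z\big(a\,\partial_z|\Omega|^2\big)-2a|\Omega'|^2+2K|\Omega|^2 .
\end{equation}
Since $u=\eps/|P|$ and $|\Omega|=\eps|V|/u$, where $V$ is the part of $w$ normal to $P$, this is a version of \eqref{AC}.

For $\mu>0$ let $q=(|\Omega|^2+\mu^2)^{1/2}$. By \eqref{AC2} and Kato's inequality, $q_t\leq(aq_z)_z+Kq$. Moreover, $q_z=0$ at the endpoints, since $\Omega$ vanishes there. Write $J=[z_0,z_1]$, and set
\begin{equation*}
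Q(z,t)=e^{-K(t-t_0)}\int_{z_0}^zq(y,t)\,dy,\qquad m=Q(z_1,t_0).
\end{equation*}
Then
\begin{equation*}
Q_t\leq aQ_{zz},\qquad Q(z_0,t)=0,\qquad Q(z_1,t)\leq m .
\end{equation*}
As $\mu\to0$ we have $m\to\|w(t_0)\|$, so the last inequality gives \eqref{semi1}.

For \eqref{semi2}, by symmetry we may assume that the given interval contains $z_1$. Then
\begin{equation}\label{barrier}
Q\leq\frac mR\big(\phi(f)+t\big)+\mu|J|
\end{equation}
holds on the parabolic boundary. Indeed, at time $t_0$ we have $Q\leq\mu|J|$ to the left of the interval, and $Q\leq m$ on it. At $z_1$ we have $\phi(f)+t\geq R$ for all $t\geq t_0$, because the endpoint is fixed. By \eqref{basic} and the maximum principle, \eqref{barrier} holds everywhere. Evaluating it at time $t_1$ at the largest $z$ with $\phi(f(z,t_1))\leq r$, and letting $\mu\to0$, we obtain \eqref{semi2}.
\end{proof}

We can now prove the stability estimate:

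\begin{proof}[Proof of Theorem \ref{thm_stab}]
Write $\cA=\cA_R(\gamma(0),\tilde\gamma(0))$, which we may assume to be finite. Both sides of \eqref{stab} are continuous in $T$, so we may also assume that $T$ is regular for both flows. Fix $\eta>0$.\\

\noindent\emph{Step 1: approximate ramps.} We claim that there are $\eps>0$, $T'\leq T$ and smooth maps $G,\tilde G:[0,1]\times[0,T']\to N$ with the following properties:
\begin{enumerate}
\item[(a)] For $t$ near $0$, both $G(t)$ and $\tilde G(t)$ are equal to the same fixed arc.
\item[(b)] $G(T')=\gamma(T)$ and $\tilde G(T')=\tilde\gamma(T)$.
\item[(c)] The endpoints of $G(t)$ and $\tilde G(t)$ lie in $\{\phi>R\}$ for all $t$.
\item[(d)] $D(G)+D(\tilde G)\leq\cA+\eta$.
\end{enumerate}

Let $t_1,\dots,t_k\in(0,T)$ be the positive times that are exceptional for one of the flows, and let $s>0$ be small. Take a homotopy $h_i$ with large $i$ from an almost optimal sequence in the definition of $\cA$. Concatenating it with two linear homotopies and mollifying, we obtain a smooth homotopy from $\gamma(s)$ to $\tilde\gamma(s)$. We also join $\gamma(t_j-s)$ to $\gamma(t_j+s)$, and $\tilde\gamma(t_j-s)$ to $\tilde\gamma(t_j+s)$, by linear homotopies. By \eqref{linear} and the length bounds, we can arrange that all these homotopies together have area at most $\cA+\eta/2$, and that their endpoints stay in $\{\phi>R\}$. We now fix $s$.

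Given $0<\tau\leq s$, define $G$ and $\tilde G$ as follows. During a first time interval of length $\tau$, the map $G$ rests at $\gamma(s)$, while $\tilde G$ runs through the homotopy from $\gamma(s)$ to $\tilde\gamma(s)$. Afterwards they follow $\gamma$ and $\tilde\gamma$, except that each interval $[t_j-s,t_j+s]$ is replaced by an interval of length $\tau$, in which they run through the linear homotopies. The total time $T'$ is the same for both maps, and it is at most $T$.

On the pieces where $G$ follows $\gamma$, the field $E(G)$ converges uniformly as $\eps\to0$ to a multiple of $G_z$. So the contribution of these pieces to $D(G)$ tends to zero as $\eps\to0$, independently of $\tau$. A piece where $G$ runs through a homotopy $h(z,\lambda)$ contributes at most
\begin{equation*}
\mathrm{Area}(h)+\eps\iint|h_\lambda|\,dz\,d\lambda+C(\eps,h)\,\tau .
\end{equation*}
The same holds for $\tilde G$. Choosing first $\eps$ and then $\tau$ small, we get (d) with strict inequality. Finally, we compose with a smooth nondecreasing change of time that has derivative at most $2$, is constant near $0$ and near the break times, and is the identity outside arbitrarily short intervals. This makes $G$ and $\tilde G$ smooth, gives (a), and changes $D$ arbitrarily little. The claim follows, and from now on $\eps$ is fixed.\\

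\noindent\emph{Step 2: attaching new ends.} We extend $G$ to a continuous map $F:[-1,2]\times[0,T']\to N$. On $[1,2]$, let $F$ be the solution of \eqref{ramp} with
\begin{equation*}
F(z,0)=G(1,0),\qquad F(1,t)=G(1,t),\qquad F(2,t)=G(1,0),
\end{equation*}
and define $F$ analogously on $[-1,0]$. These data are compatible by (a), so Lemma \ref{lem_exist} (existence of ramps) applies. By (c), \eqref{basic} and the maximum principle,
\begin{equation}\label{tails}
\phi(F)+t>R\qquad\text{for } z\notin(0,1).
\end{equation}

The map $F$ is smooth on each of the three closed strips, and may have corners at $z=0$ and $z=1$. Let $\rho_\delta\geq0$ be a standard mollifier in $z$ supported in $[-\delta,\delta]$, and let $\zeta(z)$ be a cutoff function that equals $1$ on $[-\frac14,\frac54]$ and is supported in $(-\frac12,\frac32)$. Set
\begin{equation*}
F^\delta=(1-\zeta)F+\zeta\,(\rho_\delta*F).
\end{equation*}
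This map is smooth, and $E(F^\delta)$ vanishes near $z=-1$ and $z=2$. Using a partition of unity in $z$, write
\begin{equation*}
E(F^\delta)=E_0+E_-+E_+ ,
\end{equation*}
where $E_-$ is supported in $\{|z|\leq2\delta\}$, $E_+$ is supported in $\{|z-1|\leq2\delta\}$, and $E_0$ vanishes within distance $\delta$ of the corners. In what follows, error terms refer to the limit $\delta\to0$ and are uniform in time.

At distance at least $\delta$ from the corners, $F^\delta-F$ tends to zero uniformly together with its derivatives. Since $E(F)=0$ on the two new ends, this gives
\begin{equation}\label{E0}
\int_0^{T'}\|E_0\|\,dt\leq D(G)+o(1).
\end{equation}
Near a corner $z_*$, let $P_0$ and $P_1$ be the left and right limits of $(F_z,\eps)$ at $z_*$. Put $P_\theta=P_0+\theta(P_1-P_0)$ and $\theta(z)=\int_{-\infty}^{z-z_*}\rho_\delta$. For $|z-z_*|\leq2\delta$ we have
\begin{equation*}
F^\delta_t=O(1),\qquad (F^\delta_z,\eps)=P_{\theta(z)}+O(\delta),\qquad \nabla_zF^\delta_z=\theta'(z)(P_1-P_0)+O(1).
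\end{equation*}
All the vectors $P_\theta$ have last component $\eps>0$. Therefore
\begin{equation}\label{corner}
\|E_\pm\|\leq\int_0^1\frac{|P_\theta\wedge(P_1-P_0)|}{|P_\theta|^2}\,d\theta+o(1)=\angle(P_0,P_1)+o(1)\leq\pi+o(1).
\end{equation}
Moreover, by \eqref{tails} and compactness, for small $\delta$ we have
\begin{equation}\label{tails2}
\phi(F^\delta)+t>R\qquad\text{for } z\notin(2\delta,1-2\delta).
\end{equation}
\medskip

\noindent\emph{Step 3: comparison with an exact ramp.} For $\lambda\in[0,T']$, let $f^\lambda$ be the solution of \eqref{ramp} on $[-1,2]\times[\lambda,T']$ with fixed endpoints and $f^\lambda(\lambda)=F^\delta(\lambda)$. These data are compatible, because near $z=-1$ and $z=2$ the map $F^\delta$ itself solves \eqref{ramp} with fixed endpoints. The field $w=\partial_\lambda f^\lambda$ solves \eqref{lin} and vanishes at the endpoints. Differentiating the identity $f^\lambda(\lambda)=F^\delta(\lambda)$ in $\lambda$ gives
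\begin{equation*}
w(\lambda)=E(F^\delta)(\lambda).
\end{equation*}
By linearity $w=w_0+w_-+w_+$, where the summands solve \eqref{lin} with zero boundary values and initial values $E_0(\lambda)$, $E_-(\lambda)$ and $E_+(\lambda)$. These initial values vanish near the endpoints, so the summands are smooth. Now
\begin{equation*}
\bigg|\frac{d}{d\lambda}\int_{f^\lambda(T')}\omega\,\bigg|=\bigg|\int_{-1}^2d\omega(w,f^\lambda_z)\,dz\,\bigg|\leq\int_{\{\phi(f^\lambda(T'))\leq r\}}|P\wedge w|\,dz .
\end{equation*}
We apply Lemma \ref{lem_semi} (semi-local estimate), using \eqref{semi1} for $w_0$ and \eqref{semi2} for $w_\pm$. The latter is justified by \eqref{tails2}. Integrating in $\lambda$ and inserting \eqref{E0} and \eqref{corner}, we obtain
\begin{equation}\label{duhamel}
\bigg|\int_{F^\delta(T')}\omega-\int_{f^0(T')}\omega\,\bigg|\leq e^{KT}\left(D(G)+2\pi T\,\frac{r+T}{R}\right)+o(1).
\end{equation}
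By \eqref{tails} the new ends lie in $\{\phi>R-T\}$, so they miss the support of $\omega$. Together with (b), this shows that $\int_{F^\delta(T')}\omega\to\int_{\gamma(T)}\omega$.

The same argument applies to $\tilde G$. By (a) it leads to the same initial arc $F^\delta(0)$, and hence to the same solution $f^0$. Adding the two estimates \eqref{duhamel}, using (d), and letting first $\delta\to0$ and then $\eta\to0$, we obtain \eqref{stab}.
\end{proof}

It remains to deduce the other results from the introduction.

\begin{proof}[Proof of Theorem \ref{thm_uniq}]
Given $R$, by properness there is an $\ell$ such that both flows lie in $\{\phi>R\}$ for $|x|\geq\ell$ and all times. We apply Theorem \ref{thm_stab} (local stability) to their restrictions to $[-\ell,\ell]\times[0,t]$. The initial arcs are equal and rectifiable, so the term $\cA_R$ vanishes. Letting $R\to\infty$, we see that $\gamma(t)$ and $\tilde\gamma(t)$ define the same current for every $t$.

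To recover the curves from the currents, we use the following unique continuation theorem \cite[Theorem 4.1]{ESS}. If a smooth vector valued function $v(y,t)$, defined for $t\leq0$ near the origin, satisfies $|v_t-v_{yy}|\leq C(|v|+|v_y|)$ and vanishes to infinite order at the origin, then $v(\cdot,0)$ vanishes near $y=0$.

Fix a time $t$ that is regular for both flows, and let $\alpha,\beta:\R\to N$ be oriented unit speed parametrizations of $\gamma(t)$ and $\tilde\gamma(t)$. We claim that if the set $\{(s,s'):\alpha(s)=\beta(s')\}$ has an accumulation point $(s_0,s_0')$, then
\begin{equation}\label{agree}
\beta(s')=\alpha\big(s_0\pm(s'-s_0')\big)\qquad\text{for all } s'.
\end{equation}
Indeed, the two curves are tangent at this point. So in local coordinates both flows are graphs over the same axis, and they solve a system $U_t=A(y,U,U_y)U_{yy}+B(y,U,U_y)$ with a scalar $A>0$. Their difference $v$ solves a linear system with smooth coefficients and scalar leading coefficient, which we can normalize to be $1$ by a time dependent change of the variable $y$. At time $t$ the zeros of $v$ accumulate, so all spatial derivatives of $v$ vanish at the point. By the equation, so do all space-time derivatives. Unique continuation now gives \eqref{agree} near $s_0'$. The same argument shows that the maximal interval on which \eqref{agree} holds has no finite endpoint, which proves the claim.

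The claim also applies with $\beta=\alpha$. An identity $\alpha(s)\equiv\alpha(s+c)$ with $c\neq0$ contradicts properness, and an identity $\alpha(s)\equiv\alpha(c-s)$ contradicts $\alpha'(c/2)\neq0$. Hence the pairs $s\neq s'$ with $\alpha(s)=\alpha(s')$ do not accumulate. By properness, there is thus an open set in which $\alpha$ consists of a single embedded arc, traversed once. Since the currents agree, $\beta$ passes through every point of this arc. As $\beta$ is proper, the claim yields \eqref{agree}, and the sign is positive because the two currents are equal and nonzero.

Finally, the common regular times are dense. By continuity and properness, the images agree at all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plane}]
Fix $R$ and $\eta>0$, and choose $\ell>2$ such that both flows lie in $\{\phi>R\}$ for $|x|\geq\ell-1$ and all times. By the Schoenflies theorem, $(x,0)\mapsto\gamma(x,0)$ extends to a homeomorphism $\R^2\to N$. Homeomorphisms of surfaces can be approximated locally uniformly by diffeomorphisms \cite{Mun}, and $\gamma(0)$ has measure zero. We can therefore find $\delta\in(0,1)$ and a diffeomorphism $\Phi:\R^2\to N$ with the following properties. The image of the rectangle $U=[-\ell,\ell]\times[-\delta,\delta]$ has area less than $\eta$, the images of its vertical sides lie in $\{\phi>R\}$, and
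\begin{equation}\label{close}
\big|\Phi^{-1}(\gamma(x,0))-(x,0)\big|<\delta\qquad\text{for } |x|\leq\ell+1.
\end{equation}
For small $s>0$, \eqref{close} also holds for $\gamma(s)$ and $\tilde\gamma(s)$. After a slight change of $\ell$, the curves $\Phi^{-1}\gamma(s)$ and $\Phi^{-1}\tilde\gamma(s)$ are transversal to the vertical sides of $U$.

Starting at $x=0$, follow $\Phi^{-1}\gamma(s)$ in both directions until it first meets $\partial U$. This defines a parameter interval $J\supset[-\ell+1,\ell-1]$ and an embedded arc that joins the two vertical sides. The part of $U$ below this arc is a quadrilateral with smooth sides and transversal corners, and hence is a bi-Lipschitz image of a square. This gives a Lipschitz homotopy from $\gamma(s)|_J$ to the image of the bottom side of $U$, which has area less than $\eta$ and whose endpoints stay in $\{\phi>R\}$. The same construction for $\tilde\gamma$ gives an interval $\tilde J$. Since reparametrizations sweep out no area, we conclude that
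\begin{equation*}
\cA_R\big(\gamma(s)|_J,\tilde\gamma(s)|_{\tilde J}\big)\leq2\eta .
\end{equation*}
Given $t>0$, we choose $s<t$ and apply Theorem \ref{thm_stab} (local stability) to the smooth flows $\gamma|_{J\times[s,t]}$ and $\tilde\gamma|_{\tilde J\times[s,t]}$. The discarded parts of both flows stay in $\{\phi>R\}$. Letting $\eta\to0$ and $R\to\infty$, we see that $\gamma(t)$ and $\tilde\gamma(t)$ define the same current. Since they are properly embedded, they agree up to reparametrization.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_can}]
The manifold $N\times\R$ satisfies \eqref{ambient} with the function $\phi+y^2/2$, where $y$ is the last coordinate. The graphs $\Gamma_i=(f_i,\eps_iz)$ are smooth curve shortening flows in $N\times\R$ with fixed endpoints. Given a compactly supported $1$-form $\omega$ on $N$, let $\hat\omega$ be its pullback to $N\times\R$, multiplied by a cutoff function in $y$ that equals $1$ near $0$. Since $i\eps_i\to0$, we have $\int_{f_i(t)}\omega=\int_{\Gamma_i(t)}\hat\omega$ for large $i$.

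Fix $R$, and choose $\ell$ such that $\phi(\gamma_0(x))>R+1$ for $|x|\geq\ell$. For large $i$, the part of $\Gamma_i(0)$ with $|z|\geq\ell$ lies in $\{\phi>R\}$. Sliding the endpoints along this part sweeps out no area, and on $[-\ell,\ell]$ we can use \eqref{linear}. Hence, as $i,j\to\infty$,
\begin{equation*}
\cA_R\big(\Gamma_i(0),\Gamma_j(0)\big)\to0,\qquad \cA_R\big(\Gamma_i(0),(\gamma_0,0)|_{[-\ell,\ell]}\big)\to0 .
\end{equation*}
By Theorem \ref{thm_stab} (local stability), for all large $R$ we obtain
\begin{equation*}
\limsup_{i,j\to\infty}\bigg|\int_{f_i(t)}\omega-\int_{f_j(t)}\omega\,\bigg|\leq\frac{C(\omega,t,K)}{R}.
\end{equation*}
Thus the currents $f_i(t)$ converge. Interlacing two approximating sequences shows that the limit is independent of all choices. Finally, if $\gamma$ is a proper singular curve shortening flow with initial condition $\gamma_0$, we increase $\ell$ so that $\phi(\gamma)>R$ for $|x|\geq\ell$ and all times. The same estimate, applied to $\Gamma_i$ and $(\gamma,0)|_{[-\ell,\ell]}$, then shows that the limit is $\gamma(t)$.
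\end{proof}

\begin{thebibliography}{BBBL03}

\bibitem[AC05]{AC} G.~Anderson and B.~Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations \textbf{23} (2005).

\bibitem[AG92]{AG} S.~Altschuler and M.~Grayson, \emph{Shortening space curves and flow through singularities}, J. Differential Geom. \textbf{35} (1992).

\bibitem[Ang91]{Ang} S.~Angenent, \emph{Parabolic equations for curves on surfaces. II. Intersections, blow-up and generalized solutions}, Ann. of Math. \textbf{133} (1991).

\bibitem[BBBL03]{BBBL} G.~Barles, S.~Biton, M.~Bourgoing and O.~Ley, \emph{Uniqueness results for quasilinear parabolic equations through viscosity solutions' methods}, Calc. Var. Partial Differential Equations \textbf{18} (2003).

\bibitem[BK22]{BK} R.~Bamler and B.~Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. \textbf{228} (2022).

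\bibitem[BL25]{BL} R.~Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[Bre00]{Bre} A.~Bressan, \emph{Hyperbolic systems of conservation laws}, Oxford University Press, 2000.

\bibitem[CK20]{CK} K.-S.~Chou and Y.-C.~Kwong, \emph{General initial data for a class of parabolic equations including the curve shortening problem}, Discrete Contin. Dyn. Syst. \textbf{40} (2020).

\bibitem[CW16]{CW} J.-B.~Chen and J.-Y.~Wu, \emph{Pinching estimates for solutions of the linearized Ricci flow system in higher dimensions}, Differential Geom. Appl. \textbf{46} (2016).

\bibitem[CY07]{CY} B.-L.~Chen and L.~Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem[CZ98]{CZ} K.-S.~Chou and X.-P.~Zhu, \emph{Shortening complete plane curves}, J. Differential Geom. \textbf{50} (1998).

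\bibitem[Dec97]{Dec} K.~Deckelnick, \emph{Weak solutions of the curve shortening flow}, Calc. Var. Partial Differential Equations \textbf{5} (1997).

\bibitem[DS23]{DS} P.~Daskalopoulos and M.~Saez, \emph{Uniqueness of entire graphs evolving by mean curvature flow}, J. Reine Angew. Math. \textbf{796} (2023).

\bibitem[ES\v{S}03]{ESS} L.~Escauriaza, G.~Seregin and V.~\v{S}ver\'ak, \emph{$L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness}, Russian Math. Surveys \textbf{58} (2003).

\bibitem[Has21]{Has} R.~Haslhofer, \emph{Uniqueness and stability of singular Ricci flows in higher dimensions}, arXiv preprint, 2021.

\bibitem[H\"at15]{Hat} J.~H\"attenschweiler, \emph{Curve shortening flow in higher dimension}, PhD thesis, ETH Z\"urich, 2015.

\bibitem[Lau13]{Lau} J.~Lauer, \emph{A new length estimate for curve shortening flow and low regularity initial data}, Geom. Funct. Anal. \textbf{23} (2013).

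\bibitem[LM21]{LM} M.-C.~Lee and J.~Ma, \emph{Uniqueness theorems for non-compact mean curvature flow with possibly unbounded curvatures}, Comm. Anal. Geom. \textbf{29} (2021).

\bibitem[LSU68]{LSU} O.~Ladyzhenskaya, V.~Solonnikov and N.~Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, American Mathematical Society, 1968.

\bibitem[Mun60]{Mun} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960).

\bibitem[Pea22]{Pea} L.~Peachey, \emph{Non-uniqueness of curve shortening flow}, arXiv preprint, 2022.

\bibitem[Per03]{Per} G.~Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem[Tam10]{Tam} L.-F.~Tam, \emph{Exhaustion functions on complete manifolds}, Recent advances in geometric analysis, Adv. Lect. Math. \textbf{11}, International Press, 2010.

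\end{thebibliography}

\end{document}
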